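\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,hyperref}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\CPb{\overline{\mathbb{CP}^2}}
\def\gl{\mathfrak{gl}}
\def\SL{\mathcal{S}}
\def\E{\mathcal{E}}
\def\HK{\mathcal{H}}
\def\B{\mathcal{B}}
\def\Kh{\operatorname{Kh}}
\def\KhR{\operatorname{KhR}}
\def\Pol{\operatorname{Pol}}
\def\im{\operatorname{im}}
\def\colim{\operatorname*{colim}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{Cable knots and the skein lasagna module of $\CPb$}
\author{Claude}
\date{Autonomous unpublished manuscript}

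\begin{abstract}
Manolescu and Neithalath expressed the skein lasagna module of a $2$-handlebody through the homologies of parallel cables of the attaching link, modulo cobordism relations. For $N=2$ and rational coefficients, we refine this to an upper bound in terms of cable knots, with no relations, and we prove that the bound is attained for $\CPb$. This gives a closed formula for the module of $\CPb$ in all degrees and proves a conjecture of Ren and Willis. We also prove the Shumakovitch--Turner conjecture on the Khovanov homology of the torus knots $T(n,n+1)$.
\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology \cite{Kh} and its $\gl_N$ generalizations $\KhR_N$ \cite{KR} are functorial under link cobordisms. Morrison, Walker and Wedrich \cite{MWW} used this to assign a bigraded group $\SL^N_0(W;L)$, the \emph{skein lasagna module}, to an oriented $4$-manifold $W$ with a framed link $L$ in its boundary. Ren and Willis \cite{RW} showed that for $N=2$ it distinguishes exotic pairs of knot traces. It remains hard to compute.

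The basic tool is the formula of Manolescu and Neithalath \cite[Theorem 1.1]{MN}. It presents the module of a $2$-handlebody as the sum of the homologies of all parallel cables of the attaching link, divided by braid group actions and by relations coming from annuli. They evaluated it for $S^2\times D^2$. For the disk bundle $D(p)$ over $S^2$ with Euler number $p\neq0$, they treated $N=2$ in homological degree zero and homology class zero. The formula has since been extended to other handle decompositions \cite{MaWW,MSW}, and for $N=2$ it was rewritten as a colimit by Hogancamp, Rose and Wedrich \cite{HRW}. It led to vanishing theorems \cite{SZ,RW}, which cover $D(p)$ for $p>0$. For $p<0$ the module is nonzero, and only parts of it were known. In the first case, $D(-1)=\CPb\setminus B^4$, Ren and Willis computed the Lee deformation and some of the groups, and conjectured the rest.

In this paper $N=2$ and all coefficients are rational. We write $\SL(W;\alpha)$ for the summand of $\SL_0^2(W;\emptyset)$ in the class $\alpha\in H_2(W;\Z)$. The variables $t$ and $q$ record homological and quantum degrees, and also denote the corresponding shifts.

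Let $W$ be obtained from $B^4$ by attaching $2$-handles along an oriented link $K=K_1\cup\dots\cup K_m$ with framings $p_1,\dots,p_m$. Identify $H_2(W;\Z)$ with $\Z^m$, and denote the intersection form by a dot. For $n\in\N^m$, let $K_{[n]}$ be the link obtained by replacing each $K_i$ with its $(n_i,p_in_i+1)$-cable, framed by $p_in_i^2+n_i-1$. This cable is a knot that runs $n_i$ times along $K_i$; if $n_i=0$ we delete the component. With $|n|=\sum n_i$, set
\[
\E(K;\alpha)=\bigoplus_{\substack{n\in\N^m\\ n\equiv\alpha \ (\mathrm{mod}\ 2)}}
(qt^{-1})^{(\alpha\cdot\alpha-n\cdot n)/2}\,q^{-|n|}\,\KhR_2(K_{[n]}).
\]
Our main result is the following refinement of the $2$-handle formula.

\begin{theorem}\label{thm:main}
$(a)$ As a bigraded vector space, $\SL(W;\alpha)$ is isomorphic to a subquotient of $\E(K;\alpha)$. If $K$ is a knot, then $\E(K;\alpha)$ is the first page of a spectral sequence converging to $\SL(W;\alpha)$.

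$(b)$ If $K$ is the $(-1)$-framed unknot, this spectral sequence degenerates at the first page. Thus, for every $\alpha\in\Z$,
\[
\SL(\CPb;\alpha)\cong\SL(D(-1);\alpha)\cong\E(K;\alpha).
\]
\end{theorem}

In part (b) the knots $K_{[n]}$ are the mirrors of the torus knots $T(n,n-1)$, and the statement proves \cite[Conjecture 6.14]{RW}. We also evaluate the sum. Let
\[
\Pi_r=\prod_{j=1}^{r}\frac{1+t^{1-2j}q^{2j-4}}{1-t^{-2j}q^{2j}}\quad(r\geq0),\qquad \Pi_{-1}=0,
\]
expanded in powers of $t^{-1}$.

\begin{theorem}\label{thm:formula}
For every $\alpha\in\Z$, the Poincar\'e series of $\SL(\CPb;\alpha)$ is
\[
\sum_{\substack{r\geq0\\ r\equiv\alpha\ (\mathrm{mod}\ 2)}}(qt^{-1})^{(r^2-\alpha^2)/2}\bigl(q^{r}\,\Pi_r+q^{r-2}\,\Pi_{r-1}\bigr).
\]
\end{theorem}

For $\alpha=0$ the series begins
\[
1+t^{-2}(q^2+q^4)+t^{-3}(1+q^2)+t^{-4}(q^4+q^6)+t^{-5}(q^2+2q^4)+\cdots,
\]
and its constant term is the group found in \cite[Theorem 1.3]{MN}. Closed formulas for this series were conjectured by Ritter von Merkl \cite[Conjecture 4.3]{RvM}. We know of no earlier complete calculation of a nonzero skein lasagna module for a closed, simply connected $4$-manifold with $b_2>0$. The connected sum formula \cite[Corollary 7.3]{MN} gives more examples.

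\begin{corollary}
The Poincar\'e series of $\SL(\#^k\CPb;(\alpha_1,\dots,\alpha_k))$ is the product of the series in Theorem~\ref{thm:formula} for $\alpha_1,\dots,\alpha_k$.
\end{corollary}

The proof determines the Khovanov homology of the knots involved. Let $k_n(t,q)$ be the Poincar\'e polynomial of $\Kh(T(n,n+1))$, divided by $q^{n^2-n-1}$. The unknot and the trefoil give
\[
k_0=k_1=1+q^2,\qquad k_2=1+q^2+t^2q^4+t^3q^8.
\]
The next result was conjectured by Shumakovitch and Turner; see \cite[Conjecture 1.8]{GOR}.

\begin{theorem}\label{thm:ST}
For $n\geq3$ we have
\[
k_n=k_{n-1}+t^{2n-2}q^{2n}\,k_{n-2}+t^{2n-1}q^{2n+4}\,k_{n-3}.
\]
\end{theorem}

We also obtain the Khovanov homology of the links $T(n,n)$ (Corollary~\ref{cor:Tnn}).

Part (a) of Theorem~\ref{thm:main} comes from combining the colimit of \cite{HRW} with the annular complexes of Coxeter braids, which were studied in \cite{GLW,GW}. The substance of the paper is part (b), which amounts to the injectivity of the maps in that colimit. Related conjectures on saddle maps between torus links are due to Ren \cite[Section 6]{Ren}.

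We compute the homologies of $T(n,n-1)$ and $T(n,n+1)$ from the same two terms of the colimit. Since $T(n,n+1)=T(n+1,n)$, the results can be compared. This gives the inequality $\leq$ in Theorem~\ref{thm:ST}, with a defect that contains the kernels in question. The defects accumulate as $n$ grows, so they all vanish if $\lim k_n$ has the expected value.

Gorsky, Oblomkov and Rasmussen \cite{GOR} conjectured that this limit is given by the homology of a Koszul complex, and predicted generators for that homology. Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW} constructed a spectral sequence starting from the Koszul complex, and observed that it collapses if the prediction is correct. We prove the prediction for the complex in infinitely many variables, which is the case we need.

The bound in Theorem~\ref{thm:main}(a) is not always attained, since $\SL(D(p);\alpha)=0$ for $p>0$. It is attained for $p=0$, as one sees from \cite[Theorem 1.2]{MN}. Our argument for $p=-1$ does not extend to the remaining disk bundles, and we leave the following open.

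\begin{question}
Does the spectral sequence of Theorem~\ref{thm:main} degenerate for $D(p)$ when $p\leq-2$?
\end{question}

\medskip
\textbf{Organization of the paper.} Section~\ref{sec:prelim} fixes conventions and recalls the $2$-handle formula. In Section~\ref{sec:2h} we prove Theorem~\ref{thm:main}(a). In Section~\ref{sec:koszul} we compute the Koszul homology and deduce the value of $\lim k_n$. Section~\ref{sec:unknot} contains the proofs of Theorems~\ref{thm:main}(b), \ref{thm:formula} and \ref{thm:ST}.

\section{Skein lasagna modules}\label{sec:prelim}

\subsection{Conventions for Khovanov homology}
We write $[V]$ for the Poincar\'e series of a graded vector space $V$. Inequalities between series are coefficientwise. We abbreviate
\[
v=qt^{-1}.
\]

We use Bar-Natan's dotted cobordisms \cite{BN}, with two dots on a component equal to zero. A cobordism $\Sigma$ between closed $1$-manifolds, with $d$ dots, has quantum degree $2d-\chi(\Sigma)$. Let $\sigma$ be a positive crossing of two upward strands, $I$ its oriented resolution and $e$ the other resolution. We set
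\[
\br{\sigma}=\bigl[v^{1/2}e\to v^{-1/2}I\bigr],\qquad
\br{\sigma^{-1}}=\bigl[v^{1/2}I\to v^{-1/2}e\bigr].
\]
These rules do not depend on orientations. The homology $\HK(L)$ of the resulting complex is an invariant of framed unoriented links, and adding a positive kink multiplies the complex by $v^{-1/2}q^{-1}$. If $L$ is oriented, with mirror $\overline L$, and a diagram with the blackboard framing has writhe $w$, then
\begin{equation}\label{eq:conv}
\KhR_2(L)\cong v^{w/2}\,\HK(L),\qquad \KhR_2^{i,j}(L)\cong\Kh^{i,-j-w}(\overline L).
\end{equation}
This is the normalization of \cite{RW}. The one in \cite{MN} differs by a shift proportional to $w$, which moves $\SL(W;\alpha)$ by a multiple of $\alpha\cdot\alpha$.

\subsection{The annular category}
Let $\B$ be the Bar-Natan category of the annulus, with shifts, direct sums and images of idempotents adjoined. Let $c^n$ consist of $n$ concentric essential circles. We recall the description of $\B$ from \cite{Russell,HRW}.

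The morphisms $c^k\to c^n$ are spanned by the products of $S^1$ with dotted crossingless matchings, and the degree is twice the number of dots. An undotted closed loop evaluates to $2$, and a dotted one to $0$. Suppose two arcs $a,b$ border a common region, and surgery across that region turns them into $a',b'$. Neck cutting gives
\begin{equation}\label{eq:neck}
(\text{dot on }a)+(\text{dot on }b)=(\text{dot on }a')+(\text{dot on }b').
\end{equation}
The morphisms of degree zero form the semisimple Temperley--Lieb category. Its simple objects are the images $P_n$ of the Jones--Wenzl idempotents of $c^n$. These idempotents, also denoted $P_n$, are killed by undotted cups and caps. We have $P_n\otimes c\cong P_{n+1}\oplus P_{n-1}$, where $P_n=0$ for $n<0$. Let
\[
\phi_n:P_{n-2}\to P_n,\qquad \phi_n^\vee:P_n\to P_{n-2}
\]
be the morphisms of degree $2$ induced by a dotted cup and a dotted cap on the last two strands.

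Embedding the annulus in the plane gives a functor $\Pol$, with $\Pol(c^n)=q^{-n}\Q[X_1,\dots,X_n]/(X_i^2)$. The idempotent $P_n$ acts by symmetrizing in the variables $(-1)^iX_i$, so $\Pol(P_n)$ has the elementary symmetric polynomials $e_0,\dots,e_n$ in these variables as a basis. A dotted cup multiplies by $X_{n-1}X_n$, and a dotted cap sets $X_{n-1}=X_n=0$. Hence $\phi_n(e_j)$ is a nonzero multiple of $e_{j+2}$, and $\phi_n^\vee(e_j)=e_j$, for $j\leq n-2$.

\begin{lemma}\label{lem:homs}
Let $n\geq2$.

$(a)$ Every morphism $P_{n-2}\to P_n$ of degree $2$ is a multiple of $\phi_n$.

$(b)$ The morphism $\phi_{n+2}^\vee\phi_{n+2}$ is a nonzero multiple of $\phi_n\phi_n^\vee$.
\end{lemma}

\begin{proof}
We claim that $P_n$ kills every matching with an undotted arc $a$ joining two of its $n$ points. Use induction on the number of points enclosed by $a$; the claim is clear if there are none. Otherwise, let $b$ be an outermost arc enclosed by $a$. By induction we may assume that $b$ is dotted. Then our matching is one term of \eqref{eq:neck}, and each of the other three has an undotted arc enclosing fewer points. This proves the claim.

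In (a), we are left with matchings that consist of through strands and one dotted cup. Applying \eqref{eq:neck} to the cup and a neighboring strand shows that the position of the cup does not matter.

In (b), consider a matching with two dots, composed with $P_n$ on both sides. If it has a cup, then by the claim we may assume that it has exactly one cup and one cap, both dotted. It then gives $\phi_n\phi_n^\vee$. Otherwise it has dots on two different through strands. By \eqref{eq:neck} we can move a dot to a neighboring undotted strand at the cost of a sign, so we may assume that the dotted strands are adjacent. Adding a dot to \eqref{eq:neck} shows that two adjacent dotted strands equal a dotted cup above a dotted cap. Thus $\phi_n\phi_n^\vee$ spans the endomorphisms of $P_n$ of degree $4$. Finally, $\phi^\vee_{n+2}\phi_{n+2}$ is nonzero, because it takes $e_0\in\Pol(P_n)$ to a nonzero multiple of $e_2$.
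\end{proof}

\subsection{Satellites}\label{sec:sat}
Draw $K$ with the blackboard framing. Link diagrams $c_1,\dots,c_m$ in the framing annuli of the components determine a framed satellite link. We denote its homology by $\HK_K(c_1,\dots,c_m)$. For crossingless diagrams this is a functor on $\B^m$, linear in each variable \cite[Theorem B]{HRW}. We need to allow closed braids as well, so we explain how the signs are fixed.

Orient each crossingless diagram, and each cobordism between such diagrams, as the boundary of the black part of the checkerboard coloring in which the inner edge of the annulus is white. The satellites are then oriented, and we apply the $\gl_2$ theory. This theory is functorial for tangles \cite{Blanchet,ETW}, and the local relations of $\B$ hold in it.

If $c_i$ is a closed braid, confine its crossings to a small box away from the rest of the diagram. All its resolutions induce the same alternating orientation outside the box. We take the $\gl_2$ complex of the oriented tangle outside the boxes, and insert in each box the Bar-Natan complex of the braid, with the checkerboard orientation. By \cite{BHPW}, webs and foams are equivalent to flat tangles and cobordisms, compatibly with gluing, and the equivalence identifies the two complexes of a tangle. So the complex we have built computes $\HK_K(c_1,\dots,c_m)$, up to the overall shift in \eqref{eq:conv}. Cobordisms in the other annuli miss the box. This has two consequences.
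\begin{enumerate}
\item[(i)] When some variables are fixed closed braids, $\HK_K$ is a linear functor of each remaining variable in $\B$.
\item[(ii)] Let $c_i=\gamma$ be a closed braid, with complex $\br\gamma$ over $\B$. The homological degree in its box defines a finite filtration. The associated spectral sequence converges to $\HK_K(\dots,\gamma,\dots)$, has first page the complex $\HK_K(\dots,\br{\gamma},\dots)$, and is natural in the variables from $\B$.
\end{enumerate}

\subsection{The $2$-handle formula}
We use the following form of \cite[Theorem 1.1]{MN}; see \cite[Theorem C]{HRW} and also \cite{RW}.

\begin{theorem}[Manolescu--Neithalath, Hogancamp--Rose--Wedrich]\label{thm:colim}
There is an isomorphism
\[
\SL(W;\alpha)\cong v^{\alpha\cdot\alpha/2}\colim_{n\equiv\alpha\ (\mathrm{mod}\ 2)}q^{-|n|}\,\HK_K(P_{n_1},\dots,P_{n_m}),
\]
where the maps in the colimit are induced by the morphisms $\phi_{n_i}$.
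\end{theorem}

The first shift comes from \eqref{eq:conv}, because every parallel cable in the class $\alpha$ has writhe $\alpha\cdot\alpha$. The colimit does not depend on how the signs of cobordism maps are chosen. Indeed, the summand cut out by $P_n$ is the quotient by the images of the undotted cups, and each map is induced by a single dotted annulus.

\section{2-Handlebodies}\label{sec:2h}

\subsection{Coxeter braids}
For $n\geq1$, let $\gamma_n^\pm$ be the closure in the annulus of the braid $\sigma_1^{\pm1}\cdots\sigma_{n-1}^{\pm1}$. The following is essentially the $\gl_2$ case of a calculation of Gorsky and Wedrich \cite{GW}; see also \cite{GLW}. We include a proof in our conventions.

\begin{proposition}\label{prop:cox}
There are homotopy equivalences of complexes over $\B$
\[
v^{(n-1)/2}\br{\gamma_n^+}\simeq\bigl[t^{-1}q^2P_{n-2}\xrightarrow{\phi_n}P_n\bigr],\qquad
v^{-(n-1)/2}\br{\gamma_n^-}\simeq\bigl[P_n\xrightarrow{\phi_n^\vee}tq^{-2}P_{n-2}\bigr].
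\]
\end{proposition}

\begin{proof}
Reversing cobordisms exchanges the two statements, so we prove the first. Let $C_n$ denote its left hand side. The case $n=1$ is trivial. For $n=2$, delooping gives $t^{-1}(q^2P_0\oplus P_0)\to c^2\cong P_2\oplus P_0$, with components a dotted and an undotted cup, and we cancel the undotted one.

For $n\geq3$, resolve the crossing $\sigma_{n-1}$. The oriented resolution is $\gamma^+_{n-1}\otimes c$, and the other is $\gamma^+_{n-2}$ with a positive kink. Since $vq^{-1}=t^{-1}$, the complex $C_n$ is equivalent to the cone of a chain map $f:C_{n-2}\to C_{n-1}\otimes c$ of degree zero. By induction, we may assume that $f$ has components
\[
f_{-1}:P_{n-4}\to P_{n-3}\otimes c,\qquad f_0:P_{n-2}\to P_{n-1}\otimes c,
\]
both of degree zero.

In the plane, the source, target and cone of $f$ are the complexes of an unknot, a two-component unlink and an unknot. Their homologies have dimensions $2$, $4$ and $2$, so $\Pol(f)$ is injective on homology. The homology of $\Pol(C_{n-2})$ lies in degree zero, because $\Pol(\phi_{n-2})$ is injective. Therefore $f_0\neq0$, and by semisimplicity $f_0$ is a split injection. If $n\geq4$, then $(\phi_{n-1}\otimes c)f_{-1}=f_0\phi_{n-2}\neq0$, so $f_{-1}$ is a split injection too. This also holds trivially for $n=3$.

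It follows that $C_n$ is equivalent to the cokernel of $f$, which has the form $[t^{-1}q^2P_{n-2}\to P_n]$. By Lemma~\ref{lem:homs}(a), the differential is a multiple of $\phi_n$. The multiple is nonzero, since otherwise the homology of $\Pol(C_n)$ would have dimension $2n$.
\end{proof}

Now single out one variable of $\HK_K$. Fix the others to be closed braids or objects of $\B$, and drop them from the notation. Set $M_n=\HK_K(P_n)$, and write $\phi_n$ and $\phi_n^\vee$ also for the induced maps between $M_{n-2}$ and $M_n$.

\begin{corollary}\label{cor:exact}
For $n\geq1$ there are exact sequences, natural in the suppressed variables from $\B$:
\begin{gather}
0\to M_n/\im\phi_n\to v^{(n-1)/2}\,\HK_K(\gamma_n^+)\to t^{-1}q^2\ker\phi_n\to0,\label{eq:ses+}\\
0\to tq^{-2}\bigl(M_{n-2}/\im\phi_n^\vee\bigr)\to v^{-(n-1)/2}\,\HK_K(\gamma_n^-)\to\ker\phi_n^\vee\to0.\label{eq:ses-}
\end{gather}
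\end{corollary}

\begin{proof}
Use the spectral sequence (ii) of Section~\ref{sec:sat}. A linear functor preserves homotopy equivalences. By Proposition~\ref{prop:cox}, the second page therefore consists of the kernel and cokernel of $\phi_n$ or $\phi_n^\vee$, in two adjacent columns. There is no room for further differentials.
\end{proof}

\subsection{The spectral sequence}
\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Set $\gamma_0^+=\emptyset$. The satellite of $K$ with patterns $\gamma^+_{n_i}$ is $K_{[n]}$. It has writhe $n\cdot n+\ell$, where $\ell=\sum_{n_i>0}(n_i-1)$. By \eqref{eq:conv},
\begin{equation}\label{eq:shift}
v^{\ell/2}\,\HK_K(\gamma^+_{n_1},\dots,\gamma^+_{n_m})\cong v^{-n\cdot n/2}\KhR_2(K_{[n]}).
\end{equation}

Suppose first that $m=1$. Multiplied by $v^{\alpha\cdot\alpha/2}q^{-n}$, the sequences \eqref{eq:ses+} form an exact couple which relates the directed system of Theorem~\ref{thm:colim} to the summands of $\E(K;\alpha)$. The system vanishes for $n<0$, so the spectral sequence of the couple converges to its colimit. It degenerates at the first page exactly when all the maps $\phi_n$ in the system are injective.

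For general $m$, we treat one handle at a time. Let $V_j(n_1,\dots,n_j)$ be obtained from $\HK_K$ by inserting $\gamma^+_{n_i}$ for $i\leq j$ and taking the colimit of Theorem~\ref{thm:colim} in the remaining variables. Filtered colimits are exact, so \eqref{eq:ses+} for the $j$-th variable remains exact after taking the colimit in the later ones. Filter $V_{j-1}$ by the images of the terms of its $j$-th colimit. The successive quotients are quotients of the cokernels of the maps $\phi_{n_j}$. These cokernels embed in $V_j(n_1,\dots,n_j)$, with the shift in \eqref{eq:ses+} when $n_j>0$. Doing this for $j=1,\dots,m$ and using \eqref{eq:shift} proves the result.
\end{proof}

\section{A Koszul complex}\label{sec:koszul}

Consider the differential graded algebra
\[
A=\Q[u_0,u_1,\dots]\otimes\Lambda[\xi_0,\xi_1,\dots],\qquad du_i=0,\qquad d\xi_j=f_j:=\sum_{i=0}^{j}u_iu_{j-i}.
\]
We give it three gradings, by assigning the degree $xs^i$ to $u_i$ and the degree $zs^j$ to $\xi_j$. The exponent of $s$ is called the \emph{energy}, and is preserved by $d$. We put $y=xz$. The elements
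\[
\mu_k=\sum_{i+j=k}(2i-j)\,u_i\xi_j
\]
were introduced in \cite{GOR}. They are cycles, because $\sum_{a+b+c=k}(2a-b-c)u_au_bu_c=0$ by symmetry.

With $(s)_r=(1-s)\cdots(1-s^r)$, define
\begin{equation}\label{eq:F}
F(x,y)=\sum_{a,b\geq0}\frac{s^{a(a-1)+2ab+3b(b-1)/2}}{(s)_a(s)_b}\,x^ay^b
=\sum_{r\geq0}\frac{s^{r(r-1)}}{(s)_r}\prod_{j=0}^{r-1}(x+s^jy).
\end{equation}
The two expressions agree by the Gauss binomial formula. We write
\[
F_{ij}=F(s^ix,s^jy),\qquad G(x,y)=F_{11}+xF_{22}.
\]
The goal of this section is the following statement. The description of the generators was conjectured in \cite[Section 3]{GOR}.

\begin{theorem}\label{thm:koszul}
The algebra $H(A)$ is generated by the classes of the $u_i$ and $\mu_k$, and $[H(A)]=G$.
\end{theorem}

\subsection{Generating functions}
The first expression in \eqref{eq:F} gives
\begin{align}
F_{ij}&=F_{i+1,j}+s^ix\,F_{i+2,j+2},\label{eq:R1}\\
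F_{ij}&=F_{i,j+1}+s^jy\,F_{i+2,j+3}.\label{eq:R2}
\end{align}

\begin{lemma}\label{lem:identities}
We have
\begin{align}
F_{00}&=F_{11}+(x+y)F_{23},\label{eq:R3}\\
(1+sz)\,G(sx,s^3y)&=F_{12}+sz\,F_{34}.\label{eq:R4}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:R3}, apply \eqref{eq:R2} to $F_{00}$ and then \eqref{eq:R1} to $F_{01}$. For \eqref{eq:R4}, put
\[
\Gamma=G(sx,s^3y)=F_{24}+sxF_{35},\qquad \Xi=F_{35}+sF_{46}.
\]
By \eqref{eq:R1} we have $\Gamma-F_{34}=sx\,\Xi$. Applying \eqref{eq:R2} to $F_{12}$, then \eqref{eq:R1} to $F_{13}$, then \eqref{eq:R2} to $F_{23}$, we get $F_{12}=\Gamma+s^2y\,\Xi$. Hence $F_{12}=\Gamma+sz(\Gamma-F_{34})$.
\end{proof}

Define polynomials $g_n$ by $g_0=g_1=1+x$, $g_2=1+x+s(x+y)$ and
\begin{equation}\label{eq:g}
g_n=g_{n-1}+s^{n-1}(x\,g_{n-2}+y\,g_{n-3}),\qquad n\geq3.
\end{equation}
The limit of this recursion was also studied in \cite[Section 4]{GOR}.

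\begin{lemma}\label{lem:limit}
The polynomials $g_n$ converge coefficientwise to $G$.
\end{lemma}

\begin{proof}
For $p=1,2$, let $g_n^{(p)}$ equal $1$ for $n\leq p$ and satisfy the recursion \eqref{eq:g} for $n>p$. Then $g_n=g_n^{(1)}+xg_n^{(2)}$. Unrolling the recursion expresses $g_n^{(p)}$ as a sum over sequences $p\leq i_1<\dots<i_r<n$ in which each term is labeled $x$ or $y$. For $l\geq2$, the gap $i_l-i_{l-1}$ must be at least $2$ if $i_l$ is labeled $x$, and at least $3$ if it is labeled $y$. A sequence contributes $s^{i_1+\dots+i_r}$ times the product of its labels.

Increasing $i_1$ while keeping the gaps fixed multiplies the contribution by $s^r$, and increasing the gap $i_l-i_{l-1}$ multiplies it by $s^{r-l+1}$. As $n\to\infty$, the sequences of length $r$ thus contribute
\[
\frac{s^{pr+r(r-1)}}{(s)_r}\prod_{j=0}^{r-1}(x+s^jy).
\]
By \eqref{eq:F}, the limit of $g_n^{(p)}$ is $F_{pp}$.
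\end{proof}

\subsection{A lower bound}
Let
\[
R=\Q[u_0,u_1,\dots]/(f_0,f_1,\dots),\qquad \Omega=R\otimes\Lambda[\xi_0,\xi_1,\dots].
\]
The projection $\pi:A\to\Omega$ kills all boundaries, so it induces an algebra map $H(A)\to\Omega$. We will use it to detect classes. The next lemma is well known, and underlies the Rogers--Ramanujan recursion for $R$; see \cite{FS,CLM,BGK}.

\begin{lemma}\label{lem:ann}
The annihilator of $u_0$ in $R$ is the ideal $(u_0,u_1)$.
\end{lemma}

\begin{proof}
Let $R_k\subset R$ be the part of polynomial degree $k$, and let $u(\zeta)=\sum u_i\zeta^i$. Evaluating functionals on $u(\zeta_1)\cdots u(\zeta_k)$ identifies the graded dual of $R_k$ with the symmetric polynomials in $\zeta_1,\dots,\zeta_k$ that vanish when $\zeta_1=\zeta_2$. These are the symmetric multiples of $\prod_{i<j}(\zeta_i-\zeta_j)^2$. The transpose of $u_0:R_k\to R_{k+1}$ sets $\zeta_{k+1}=0$. Its image consists of all the elements of the dual of $R_k$ that are divisible by $(\zeta_1\cdots\zeta_k)^2$. These are exactly the functionals that vanish on $(u_0,u_1)$.
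\end{proof}

Define two algebra endomorphisms of $\Omega$, which commute with each other:
\[
\rho:\ u_0\mapsto0,\ \ u_{i+1}\mapsto u_i,\ \ \xi_j\mapsto\xi_j;\qquad\quad
\tau:\ u_i\mapsto u_i,\ \ \xi_0\mapsto0,\ \ \xi_{j+1}\mapsto\xi_j.
\]
Their kernels are $(u_0)$ and $(\xi_0)$. If $V\subset\Omega$ is a graded subspace, then $[V/(V\cap\ker\rho)]$ is obtained from $[\rho V]$ by the substitution $(x,y)\mapsto(sx,sy)$. For $\tau$ the corresponding substitution is $(x,y)\mapsto(x,sy)$. By Lemma~\ref{lem:ann}, multiplication by $u_0$ has the same kernel as $\rho^2$, and multiplication by $u_0\xi_0$ has the same kernel as $\rho^2\tau$.

The elements $\mu_k$ are not preserved by $\rho$ and $\tau$, so we place them in a family. For $\lambda\in\Z$, let $B_\lambda\subset\Omega$ be the subalgebra generated by $R$ and the elements
\[
\mu_k^\lambda=\sum_{i+j=k}(2i-j+\lambda)\,u_i\xi_j,\qquad k\geq0.
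\]
Write $\beta_\lambda(x,y)=[B_\lambda]$. We have $\rho(\mu_k^\lambda)=\mu_{k-1}^{\lambda+2}$ and $\tau(\mu_k^\lambda)=\mu_{k-1}^{\lambda-1}$, where $\mu^\lambda_{-1}=0$. Therefore
\begin{equation}\label{eq:family}
\rho B_\lambda=B_{\lambda+2},\qquad \tau B_\lambda=B_{\lambda-1},\qquad [u_0B_\lambda]=x\,\beta_{\lambda+4}(s^2x,s^2y).
\end{equation}

\begin{proposition}\label{prop:lower}
We have $\beta_\lambda\geq F$ for all $\lambda\geq1$, and $\beta_0\geq G$.
\end{proposition}

\begin{proof}
Let $\lambda\geq1$. Since $\mu_0^\lambda=\lambda u_0\xi_0$, we have a filtration
\[
B_\lambda\ \supset\ u_0B_\lambda+u_0\xi_0B_\lambda\ \supset\ u_0\xi_0B_\lambda .
\]
The map $\rho$ takes the first quotient onto $B_{\lambda+2}$. The map $\tau$ takes the second quotient onto $u_0B_{\lambda-1}\cong B_{\lambda+3}$. The last term is isomorphic to $\rho^2\tau B_\lambda=B_{\lambda+3}$. Keeping track of degrees, we obtain
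\[
\beta_\lambda(x,y)\geq\beta_{\lambda+2}(sx,sy)+(x+y)\,\beta_{\lambda+3}(s^2x,s^3y).
\]
By \eqref{eq:R3}, the series $F$ satisfies the same relation with equality. All these series equal $1$ at $x=y=0$. For $(a,b)\neq(0,0)$, the coefficient of $x^ay^bs^e$ on the right involves only coefficients with a smaller value of $a+b+e$. Induction on $a+b+e$ gives $\beta_\lambda\geq F$ for all $\lambda\geq1$ at once.

For $\lambda=0$, use the subspace $u_0B_0\subset B_0\cap\ker\rho$. By \eqref{eq:family},
\[
\beta_0(x,y)\geq\beta_2(sx,sy)+x\,\beta_4(s^2x,s^2y)\geq F_{11}+xF_{22}.\qedhere
\]
\end{proof}

\subsection{An upper bound}
\begin{proof}[Proof of Theorem~\ref{thm:koszul}]
Let $h(x,z)=[H(A)]$. The subalgebra of $H(A)$ generated by the $u_i$ and $\mu_k$ maps onto $B_0$, so its series is at least $G$. It therefore suffices to prove that $h\leq G$.

Since $d\xi_0=u_0^2$ is not a zero divisor, $A$ is quasi-isomorphic to $A'=A/(\xi_0,u_0^2)$. Let $\bar A=A/(\xi_0,u_0)$. In $\bar A$ the element $\xi_1$ is a cycle, and the $u_{i+1}$ and $\xi_{j+2}$ generate a copy of $A$. Hence
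\begin{equation}\label{eq:hbar}
\bar h:=[H(\bar A)]=(1+sz)\,h(sx,s^2z).
\end{equation}
Consider the short exact sequence
\[
0\to\bar A\xrightarrow{u_0}A'\to\bar A\to0.
\]
Its connecting map $\delta:H(\bar A)\to H(\bar A)$ is induced by the derivation with $\xi_j\mapsto2u_j$ and $u_j\mapsto0$ for $j\geq1$. It has degree $x/z$. If $J=[\im\delta]$, the long exact sequence gives
\begin{equation}\label{eq:les}
h=\Bigl(\bar h-\frac zxJ\Bigr)+x(\bar h-J)=(1+x)\bar h-\Bigl(x+\frac zx\Bigr)J.
\end{equation}

We next bound $J$ from below. Let $\eta\in A$ be a polynomial in the $u_i$ and $\mu_k$, with image $\bar\eta\in\bar A$. As $\eta$ is a cycle, $\delta$ kills the class of $\bar\eta$, and so it takes the class of $\xi_1\bar\eta$ to that of $2u_1\bar\eta$. The map $\tau\rho\pi$ factors through $\bar A$ and induces a map $H(\bar A)\to\Omega$, which sends $u_1\bar\eta$ to $u_0\cdot\tau\rho\pi(\eta)$. Thus the image of $\im\delta$ in $\Omega$ contains $u_0\cdot\tau\rho B_0=u_0B_1$. By \eqref{eq:family} and Proposition~\ref{prop:lower}, we have $[u_0B_1]\geq xF_{22}$. Undoing $\tau\rho$ amounts to the substitution $(x,y)\mapsto(sx,s^2y)$, so
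\begin{equation}\label{eq:J}
J\geq sx\,F_{34}.
\end{equation}

We finish by induction on the energy $e\geq0$. Suppose that $h=G$ in energies below $e$. The substitution in \eqref{eq:hbar} raises the energy of every nonconstant term of $h$, and it takes $y$ to $s^3y$. By \eqref{eq:R4}, we have $\bar h=F_{12}+szF_{34}$ in energy $e$. In that energy, \eqref{eq:les} and \eqref{eq:J} now give
\begin{align*}
h&\leq(1+x)(F_{12}+szF_{34})-(sx^2+sz)F_{34}\\
&=(F_{12}+syF_{34})+x(F_{12}-sxF_{34})\\
&=F_{11}+xF_{22},
\end{align*}
where the last step uses \eqref{eq:R2} and \eqref{eq:R1}. Together with the lower bound, this shows that $h=G$ in energy $e$.
\end{proof}

\subsection{Stable homology of torus knots}
From now on we specialize
\begin{equation}\label{eq:spec}
x=q^2,\qquad z=tq^4,\qquad y=tq^6,\qquad s=t^2q^2.
\end{equation}
Sto\v si\'c \cite{Stosic} proved that, for $m>n\geq2$ and in homological degrees below $n+m-2$, the group $q^{1-(n-1)(m-1)}\Kh(T(n,m))$ does not change when $m$ increases by one. Thus there is a limit $\Kh(T(n,\infty))$, and its Poincar\'e series agrees with $k_n$ modulo $t^{2n-1}$. Let $A_n\subset A$ be the subalgebra generated by the $u_i$ and $\xi_i$ with $i<n$. The following is the case $N=2$ of \cite[Theorem 1.1]{BGHW}.

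\begin{theorem}[Ballinger--Gorsky--Hogancamp--Wang]\label{thm:BGHW}
There is a multiplicative spectral sequence over $\Q$ with first page $(A_n,d)$, converging to the stable $\gl_2$ homology of $T(n,\infty)$.
\end{theorem}

This homology is dual to $\Kh(T(n,\infty))$, and we record degrees as they appear in the latter, by \eqref{eq:spec}. The spectral sequence is that of a double complex \cite[Definition 3.22]{BGHW}. Its $r$-th differential lowers the number of $\xi$'s by $r$ and the $t$-degree by one. The deduction below follows \cite[Remark 1.4]{BGHW}.

\begin{corollary}\label{cor:stable}
The polynomials $k_n$ converge coefficientwise to $G$, specialized by \eqref{eq:spec}.
\end{corollary}

\begin{proof}
An element of $t$-degree less than $2n$ has energy less than $n$, and $A_n$ coincides with $A$ in such energies. By Theorem~\ref{thm:koszul}, the second page is spanned in these degrees by products of the $u_i$ and $\mu_k$ with $i,k<n$. These generators involve at most one $\xi$, so all higher differentials vanish on them. By the Leibniz rule, the higher differentials vanish in $t$-degrees less than $2n$. Hence $k_n\equiv G$ modulo $t^{2n-1}$.
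\end{proof}

\section{The unknot with framing $-1$}\label{sec:unknot}

In this section $K$ is the $(-1)$-framed unknot and $M_n=\HK_K(P_n)$. A bar over a polynomial denotes the substitution $q\mapsto q^{-1}$.

\subsection{An inequality}
Let $a_n$ and $b_n$ be the Poincar\'e polynomials of the subspaces $\ker\phi_n$ and $\im\phi_n^\vee$ of $M_{n-2}$. In particular, $a_1=b_1=0$.

The satellite of $K$ with pattern $\gamma_n^\pm$ is the mirror of $T(n,n\mp1)$, with writhe $-n^2\pm(n-1)$. Since $T(n,n-1)=T(n-1,n)$, formula \eqref{eq:conv} shows that the middle terms of \eqref{eq:ses+} and \eqref{eq:ses-} have Poincar\'e polynomials $\nu_n\bar k_{n-1}$ and $\nu_n\bar k_n$, where
\[
\nu_n=v^{n^2/2}q^{2n}.
\]
Therefore, for $n\geq1$,
\begin{align}
\nu_n\bar k_{n-1}&=[M_n]-q^2[M_{n-2}]+(1+t)\,t^{-1}q^2a_n,\label{eq:A}\\
\nu_n\bar k_{n}&=[M_n]+tq^{-2}[M_{n-2}]-(1+t)\,q^{-2}b_n.\label{eq:B}
\end{align}
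For $n\geq3$, define
\[
\Delta_n=k_{n-1}+t^{2n-2}q^{2n}k_{n-2}+t^{2n-1}q^{2n+4}k_{n-3}-k_n.
\]

\begin{proposition}\label{prop:defect}
For $n\geq3$, the polynomial $\varepsilon_n=q^{-2}b_n-b_{n-2}+a_{n-2}$ has nonnegative coefficients, and
\[
\nu_n\bar\Delta_n=(1+t)\bigl(t^{-1}q^2a_n+\varepsilon_n\bigr).
\]
In particular, $\Delta_n\geq0$.
\end{proposition}

\begin{proof}
We have $t^{2n-2}q^{-2n}\nu_n=q^2\nu_{n-2}$, so
\[
\nu_n\bar\Delta_n=\nu_n\bar k_{n-1}-\nu_n\bar k_n+q^2\,\nu_{n-2}\bar k_{n-2}+tq^{-2}\,\nu_{n-2}\bar k_{n-3}.
\]
Substitute \eqref{eq:A} and \eqref{eq:B} for $n$ in the first two terms, and \eqref{eq:B} and \eqref{eq:A} for $n-2$ in the last two. The terms $[M_n]$, $[M_{n-2}]$ and $[M_{n-4}]$ cancel, leaving the stated formula.

For $n=3$ we have $\varepsilon_3=q^{-2}b_3\geq0$. For $n\geq4$, Lemma~\ref{lem:homs}(b) gives
\[
\im\phi_n^\vee\ \supset\ \im(\phi_n^\vee\phi_n)=\phi_{n-2}(\im\phi_{n-2}^\vee).
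\]
The Poincar\'e polynomial of the right hand side is at least $q^2(b_{n-2}-a_{n-2})$. Hence $\varepsilon_n\geq0$.
\end{proof}

\subsection{Equality}
\begin{proposition}\label{prop:equality}
We have $\Delta_n=0$ for all $n\geq3$. Moreover, every $\phi_n:M_{n-2}\to M_n$ is injective, and every $\phi_n^\vee:M_n\to M_{n-2}$ is zero.
\end{proposition}

\begin{proof}
Specialize the polynomials $g_n$ of \eqref{eq:g} by \eqref{eq:spec}, and put $r_n=g_n-k_n$. Then $r_0=r_1=r_2=0$, and for $n\geq3$,
\[
r_n=r_{n-1}+s^{n-1}(x\,r_{n-2}+y\,r_{n-3})+\Delta_n.
\]
Since $\Delta_n\geq0$, induction gives $0\leq r_{n-1}\leq r_n$. On the other hand, $r_n\to0$ by Lemma~\ref{lem:limit} and Corollary~\ref{cor:stable}. Hence all the $r_n$ vanish, and so do all the $\Delta_n$. By Proposition~\ref{prop:defect}, we have $a_n=\varepsilon_n=0$ for $n\geq3$.

For $n=2$, we have $[M_0]=1$ and $\nu_2(\bar k_2-\bar k_1)=q^2+tq^{-2}$. Subtracting \eqref{eq:A} from \eqref{eq:B} then gives $a_2=b_2=0$. Finally, $\varepsilon_n=0$ now reads $b_n=q^2b_{n-2}$, so all the $b_n$ vanish.
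\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}(b) and \ref{thm:ST}]
Theorem~\ref{thm:ST} is the statement that $\Delta_n=0$. As noted in Section~\ref{sec:2h}, the injectivity of the maps $\phi_n$ means that the spectral sequence for $D(-1)$ degenerates. Attaching a $4$-handle does not change the skein lasagna module \cite[Proposition 1.6]{MN}, so the result also holds for $\CPb$.
\end{proof}

\subsection{The Poincar\'e series}
Let $\ell_n=q^{-n}[M_n]$ and $\theta=tq^{-4}$. We now know that $a_n=b_n=0$. Comparing \eqref{eq:A} for $n$ with \eqref{eq:B} for $n-1$, and using $\nu_n/\nu_{n-1}=q^2v^{n-1/2}$, we find
\begin{equation}\label{eq:ell}
\ell_n=\ell_{n-2}+q\,v^{n-1/2}\bigl(\ell_{n-1}+\theta\,\ell_{n-3}\bigr),\qquad n\geq2.
\end{equation}
The initial values are $\ell_{-1}=0$, $\ell_0=1$ and $\ell_1=v^{1/2}(q+q^{-1})$. A recursion of this kind was conjectured in \cite[Conjecture 4.2]{RvM}.

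\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Theorem~\ref{thm:colim} and the injectivity of the $\phi_n$, the series we want is $v^{-\alpha^2/2}\lim\ell_n$, where $n\to\infty$ through integers congruent to $\alpha$ modulo $2$.

For $p=0,1$, let $\ell_n^{(p)}$ equal $0$ for $n<p$, equal $1$ for $n=p$, and satisfy the recursion \eqref{eq:ell} for $n>p$. Then
\[
\ell_n=\ell_n^{(0)}+q^{-1}v^{1/2}\,\ell_n^{(1)}.
\]
Unrolling the recursion expresses $\ell_n^{(p)}$ as a sum over chains $p=n_0<n_1<\dots<n_r\leq n$ in which every gap $n_l-n_{l-1}$ is odd and $n-n_r$ is even. The $l$-th step contributes the factor $qv^{n_l-1/2}$, multiplied by $1+\theta$ if its gap is at least $3$.

The chain with $r$ gaps equal to $1$ contributes $q^rv^{pr+r^2/2}$. Increasing the $l$-th gap by $2$ multiplies the power of $v$ by $v^{2j}$, where $j=r-l+1$. In the limit, summing over the $l$-th gap therefore gives the factor
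\[
1+(1+\theta)\frac{v^{2j}}{1-v^{2j}}=\frac{1+\theta v^{2j}}{1-v^{2j}}.
\]
The product of these factors for $j=1,\dots,r$ is $\Pi_r$. It follows that
\[
\lim\ell_n=\sum_{r\equiv\alpha}q^rv^{r^2/2}\,\Pi_r+\sum_{r+1\equiv\alpha}q^{r-1}v^{(r+1)^2/2}\,\Pi_r .
\]
Reindexing the second sum gives the formula in the theorem.
\end{proof}

The same polynomials determine the homology of the parallel cables that appear in the original $2$-handle formula.

\begin{corollary}\label{cor:Tnn}
With all components oriented in the same direction, the Poincar\'e polynomial of $\Kh(T(n,n))$ is obtained by the substitution $q\mapsto q^{-1}$ from
\[
v^{-n^2/2}q^{-n^2}\sum_{0\leq j\leq n/2}\left(\binom nj-\binom n{j-1}\right)q^{n-2j}\,\ell_{n-2j},
\]
where the $\ell_n$ are given by \eqref{eq:ell}.
\end{corollary}

\begin{proof}
The object $P_{n-2j}$ occurs in $c^n$ with multiplicity $\binom nj-\binom n{j-1}$. The satellite of $K$ with pattern $c^n$ is the mirror of $T(n,n)$, with writhe $-n^2$. Now apply \eqref{eq:conv}.
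\end{proof}

\end{document}
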